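\documentclass{amsproc}
\usepackage{amssymb}
\usepackage{amsmath}
\theoremstyle{plain}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{lemma}{Lemma}
\newtheorem{notation}{Notation}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Rop}{\operatorname{Rop}}
\newcommand{\Cr}{\operatorname{Cr}}
\newcommand{\Wr}{\operatorname{Wr}}
\newcommand{\tb}{\operatorname{tb}}
\newcommand{\TB}{\overline{\operatorname{tb}}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}
\title{Thickness and Arc Index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The ropelength of every knot or link is shown to exceed $2.7$ times its arc index. No constant larger than $\pi$ is possible. This proves the ropelength conjecture for alternating links with any number of components, and it raises the constant for alternating knots from $1/56$ to $2.7$. The proof turns a thick link into a Legendrian link with controlled twisting. The same construction shows that the writhe of a thick knot equals its Rasmussen invariant up to an error linear in the ropelength. The arc index bound is also obtained for nonuniform thickness, with a constant independent of the weight function.
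\end{abstract}
\maketitle

\section{Introduction}

The thickness of a link $K\subset\R^3$ is its normal injectivity radius $IR(K)$, and its ropelength $\Rop(K)$ is its length divided by its thickness. Every link type contains a minimizer of ropelength, called an ideal link [CKS]. A basic problem, going back to [LSDR] and [BS], is to tell from the topology of a link how much rope it requires. G. Buck and J. Simon [BS] gave a lower bound of order $\Cr(K)^{3/4}$, where $\Cr$ is the crossing number, and for general links this exponent is the best possible. Further lower bounds were found by J. Cantarella, R. B. Kusner and J. M. Sullivan [CKS], Y. Diao [Di1], E. Denne, Y. Diao and J. M. Sullivan [DDS], and A. R. Klotz [Kl].

A long-standing conjecture asserts that alternating links require much more: their ropelength should be at least proportional to their crossing number. Diao bounded the ropelength from below by a multiple of the braid index [Di2], and he used this to settle the case of one component.

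\medskip
\noindent\textbf{ROPELENGTH OF ALTERNATING KNOTS} \emph{[Di3]}

\emph{Every alternating knot $K$ satisfies}
\[
\Rop(K)\geq\tfrac{1}{56}\Cr(K).
\]

His proof passes through the cubic lattice and a congruence between link polynomials. He pointed out that it does not apply to links, for which the conjecture remained open. For knots there is a wide gap between this bound and the known configurations. The recent account [Kl] lists $1/56$ as the best proved slope even for the $(2,m)$ torus knots, which can be tied with about $7.3$ units of rope per crossing.

In this article, we bound the ropelength of an arbitrary link from below by its arc index, with a constant within $15$ percent of the best possible one. The arc index has been used for \emph{upper} bounds on ropelength, see [CFM]. Our method comes from contact topology. Consider a field of vertical planes in $\R^3$ which makes half a turn each time the height increases by one rope diameter. Within one rope radius above or below any point of the core, there is a height at which the plane is parallel to the core. Moving each point vertically to that height, and filling in the jumps, produces a Legendrian link. The number of jumps is controlled by the length. A theorem of I. Dynnikov and M. Prasolov [DP] converts this information, for the link and its mirror image, into a bound on the arc index.

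\begin{definition}
An arc presentation of a link is an isotopic copy which lies in finitely many half-planes with a common boundary line, with a single arc in each. The arc index $\alpha(K)$ is the least possible number of half-planes, see \emph{[C]}.
\end{definition}

\begin{theorem}
Let $K$ be a $C^{1,1}$ knot or link in $\R^3$, with curvature $\kappa$. Then,

i. $\Rop(K)>2.7\,\alpha(K)$.

ii. $\displaystyle\alpha(K)\leq\frac14\Rop(K)+\frac1\pi\int_K\kappa\,ds$.
\end{theorem}

The constant $2.7$ cannot be replaced by any number larger than $\pi$, see Example 1. We do not determine its best value. The Kauffman polynomial $F_K(a,z)$ bounds the arc index from below, so Theorem 1 gives an estimate which can be computed from any diagram.

\begin{theorem}
\textbf{Ropelength of Alternating Links}

Every $C^{1,1}$ link satisfies $\Rop(K)>2.7\,(\operatorname{span}_aF_K+2)$. If $K$ is alternating, with any number of components, then
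\[
\Rop(K)>2.7\,(\Cr(K)+2).
\]
\end{theorem}

The writhe $\Wr(K)$ depends on the curve and not only on its knot type. The general upper bound for it has order $\Rop(K)^{4/3}$, see [BS] and [CDG]. The next theorem shows that the knot type determines the writhe up to a linear error. A correlation between the writhe of tight knots and the Rasmussen invariant was observed numerically by A. R. Klotz and C. J. Anderson [KA].

\begin{theorem}
Let $K$ be an oriented $C^{1,1}$ link, and let $\TB(K)$ be the maximal Thurston--Bennequin number of its link type. Then,

i. $\TB(K)\geq\Wr(K)-0.35\Rop(K)$.

ii. If $K$ is a knot, and $\nu(K)$ is either its Rasmussen invariant or twice its Ozsv\'ath--Szab\'o invariant $\tau$, then
\[
|\Wr(K)-\nu(K)|\leq0.35\Rop(K)-1.
\]
In particular, $|\Wr(K)|\leq0.35\Rop(K)-1$ for every unknot and every smoothly slice knot.
\end{theorem}

O. C. Durumeric [Du] introduced ropes of nonuniform thickness. Such a rope is the union of the balls of radii $R\mu(q)$ centered at the points $q\in K$, where $\mu:K\to(0,\infty)$ is a weight function. He defined three injectivity radii $DIR(K,\mu)\leq TIR(K,\mu)\leq AIR(K,\mu)$, which all equal $IR(K)$ when $\mu=1$. We measure the length of such a rope in units of its local radius.

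\begin{definition}
The nonuniform ropelength of $(K,\mu)$ is
\[
\Rop(K,\mu)=\frac{1}{AIR(K,\mu)}\int_K\frac{ds}{\mu}.
\]
\end{definition}

\begin{theorem}
There is a universal constant $c_0>0$ such that
\[
\Rop(K,\mu)\geq c_0\,\alpha(K)
\]
for every smooth link $K\subset\R^3$ and every smooth weight function $\mu$. In particular, $\Rop(K,\mu)\geq c_0(\Cr(K)+2)$ for every alternating link.
\end{theorem}

Since $AIR$ is the largest of the three radii, Theorem 4 holds for the other two as well. No bound on $\max\mu/\min\mu$ is assumed, so the rope may be tangled at any number of different scales.

Section 2 contains the notation and the results we quote. The Legendrian construction is given in Section 3, and it is applied to uniform thickness in Section 4. Section 5 has examples which show the limits of the estimates. Nonuniform thickness is treated in Section 6, which ends with the proofs of the theorems.

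\section{Further Notation and Definitions}

All links are oriented. The mirror image of $K$ is denoted by $K^*$, and $\gamma$ denotes a parametrization of $K$ by arclength $s$. We write $t_+=\max(t,0)$.

\begin{notation}
A diagram $D$ is a $C^1$, piecewise smooth immersion $\beta$ of a closed $1$-manifold into the plane, whose only multiple points are finitely many transverse double points, with a choice of the upper branch at each. The sum of the signs of the crossings is $w(D)$. The angle of $\beta'$ with the $x$-axis is $\varphi$. It is defined modulo $2\pi$, so $\varphi'$ is well defined.
\end{notation}

The number $w(D)$ is the linking number of the link with its push-off along the horizontal normal of $\beta$, the blackboard framing. The projection of a smooth link along almost every direction $n\in S^2$ is a diagram $D_n$. The writhe $\Wr(K)$, which is the Gauss integral over $K\times K$, is the average of $w(D_n)$, see [Fu].

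\begin{definition}
A height function for $D$ is a continuous, piecewise smooth function $h$ on the domain of $\beta$ such that, at every crossing, its value on the upper branch exceeds its value on the lower branch by more than $\pi$.
\end{definition}

\begin{definition}
A link in $\R^3$ with coordinates $(X,Y,Z)$ is Legendrian if $dZ-Y\,dX$ vanishes on it. Its Thurston--Bennequin number $\tb$ is its total linking number with a small push-off along $\partial_Z$. The maximum of $\tb$ over the smooth Legendrian links isotopic to $K$ is $\TB(K)$.
\end{definition}

We use the following known results. Dynnikov and Prasolov [DP] proved that a minimal arc presentation of a link gives Legendrian representatives of $K$ and $K^*$ with maximal $\tb$. Equivalently,
\begin{equation}\label{DP}
\alpha(K)=-\TB(K)-\TB(K^*).
\end{equation}
By H. R. Morton and E. Beltrami [MB] and M. Thistlethwaite [T],
\begin{equation}\label{MB}
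\alpha(K)\geq\operatorname{span}_aF_K+2,\qquad\text{and}\qquad\operatorname{span}_aF_K\geq\Cr(K)\ \text{ if $K$ is alternating}.
\end{equation}
The second inequality is usually stated for connected diagrams. It holds in general, since the span for a split union is the sum of the two spans plus $2$. For a knot, both invariants $\nu$ of Theorem 3 vanish on slice knots and satisfy
\begin{equation}\label{PS}
\TB(K)\leq\nu(K)-1,\qquad\nu(K^*)=-\nu(K),
\end{equation}
see [P1], [P2] and [S]. Finally, the thickness formula of [LSDR] and [CKS] states that $IR(K)$ is the smaller of $(\operatorname{ess\,sup}\kappa)^{-1}$ and half the length of the shortest chord normal to $K$ at both ends.

\section{Legendrian Lifts of a Diagram}

We work with the form
\[
\omega=\sin z\,dx+\cos z\,dy,
\]
which is familiar from the theory of plane wave fronts [A]. Set
\[
X=z,\qquad Y=x\cos z-y\sin z,\qquad Z=x\sin z+y\cos z.
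\]
This is an orientation preserving diffeomorphism of $\R^3$, and
\[
\omega=dZ-Y\,dX,\qquad\partial_Z=(\sin z,\cos z,0).
\]

\begin{lemma}\label{corners}
Let $\Gamma$ be a piecewise smooth link on which $\omega$ vanishes, and whose one-sided tangent directions are not opposite at any corner. Then the linking number of $\Gamma$ with its push-off along $\partial_Z$ is at most $\TB(\Gamma)$.
\end{lemma}

\begin{proof}
The projection to the $(X,Y)$-plane is an isomorphism on each plane $\ker\omega$. Hence a neighborhood of a corner projects to an embedded arc with a corner. Round this arc in a small disc without changing $\int Y\,dX$, and lift it by $dZ=Y\,dX$. The old and new arcs are graphs over embedded plane arcs, and they lie in a small ball which misses the rest of $\Gamma$. So the link type and the linking number with the push-off are unchanged. Doing this at every corner gives a smooth Legendrian link.
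\end{proof}

\begin{proposition}\label{lift}
If $h$ is a height function for a diagram $D$ of $K$, then
\[
\TB(K)\geq w(D)-\frac1{2\pi}\int|h'+\varphi'|.
\]
\end{proposition}

\begin{proof}
For $c\in[0,\pi)$, let $J(c)$ be the number of points at which $h+\varphi+c\equiv0$ modulo $\pi$. Call them jump points. The area formula for the map $h+\varphi$ into $\R/\pi\mathbf{Z}$ gives
\[
\int_0^\pi J(c)\,dc=\int|h'+\varphi'|.
\]
By Sard's Theorem, we can choose $c$ so that $J(c)\leq\frac1\pi\int|h'+\varphi'|$, and so that $h$ and $\varphi$ are smooth with $h'+\varphi'\neq0$ at every jump point. Consider the vertical ribbon
\[
\Sigma=\{(\beta(s),z):h(s)+c\leq z\leq h(s)+c+\pi\}.
\]
Since $h$ is a height function, $\Sigma$ is an embedded union of annuli, and its core is a link with diagram $D$. The normal of $\Sigma$ gives the blackboard framing of the core.

If $s$ is not a jump point, then exactly one number $z(s)$ in $[h(s)+c,h(s)+c+\pi]$ satisfies $z(s)\equiv-\varphi(s)$ modulo $\pi$. Along the arcs $(\beta(s),z(s))$,
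\[
\omega(\beta',z')=\Vert\beta'\Vert\sin(z+\varphi)=0.
\]
At a jump point, the one-sided limits of $z(s)$ are the two ends of the interval. Join them by the vertical segment of length $\pi$, on which $\omega$ also vanishes. We obtain a link $\Gamma\subset\Sigma$ as in Lemma \ref{corners}. Each component is a simple closed curve going once around its annulus. Therefore $\Gamma$ is isotopic to the core within $\Sigma$, and its linking number with its push-off normal to $\Sigma$ is $w(D)$.

Away from the vertical segments, $\partial_Z=\pm(-\sin\varphi,\cos\varphi,0)$ is normal to $\Sigma$. Along a vertical segment the normal of $\Sigma$ is constant, while $\partial_Z=(\sin z,\cos z,0)$ makes one left-handed half twist. Each such half twist contributes $-\frac12$, whichever way the segment is oriented. Hence the linking number of $\Gamma$ with its push-off along $\partial_Z$ is $w(D)-\frac12J(c)$, and Lemma \ref{corners} applies.
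\end{proof}

\begin{definition}
Let $b(D)$ be the least number of disjoint arcs in the domain of $\beta$, called overpasses, which contain all the upper points of the crossings and none of the lower points. Let $\Vert D\Vert=b(D)+\int|\varphi'|$.
\end{definition}

\begin{corollary}\label{cor}
Let $D$ be a diagram of $K$. Then,

i. $\alpha(K)\leq\frac1\pi\int\max(|h'|,|\varphi'|)$ for every height function $h$.

ii. $\alpha(K)\leq2\Vert D\Vert$.
\end{corollary}

\begin{proof}
i. Switching all crossings gives a diagram of $K^*$ with writhe $-w(D)$ and height function $-h$. Apply Proposition \ref{lift} to both diagrams and add. The writhes cancel, and the claim follows from (\ref{DP}) and $|u+v|+|u-v|=2\max(|u|,|v|)$.

ii. Let $h$ be $\pi+\varepsilon$ on the overpasses and decrease to $0$ just outside them. Then $\int|h'|=2(\pi+\varepsilon)b(D)$. Apply (i) and let $\varepsilon\to0$.
\end{proof}

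\section{Uniform Thickness}

\begin{lemma}\label{smooth}
Let $K$ be a $C^{1,1}$ link with $IR(K)=1$. There are smooth links $K_i$ isotopic to $K$, with $IR(K_i)>1$, whose lengths, total curvatures and writhes converge to those of $K$.
\end{lemma}

\begin{proof}
Mollify $\gamma$. The resulting curves $\gamma_i$ converge to $\gamma$ in $C^1$, with $\Vert\gamma_i''\Vert\leq1$ and $\gamma_i''\to\gamma''$ in $L^1$. By the curvature bound, the ends of a doubly normal chord of $\gamma_i$ cannot approach each other in the domain. So such chords subconverge to doubly normal chords of $\gamma$. The thickness formula gives $\liminf IR(\gamma_i)\geq1$, and we dilate by factors tending to $1$. The Gauss integrands converge pointwise, and they are uniformly bounded because the thicknesses are bounded below. Hence the writhes converge.
\end{proof}

We would like to use $h=\frac\pi2z$ as a height function. This fails at crossings where the heights differ by at most $2$. The following lemma will allow us to remove them. See [LSDR] and [DDS] for related statements about short chords.

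\begin{lemma}\label{chord}
Let $K$ be smooth with $IR(K)>1$. Let $p$ and $q=p+\ell u$ be points of $K$, where $\Vert u\Vert=1$ and $0<\ell\leq2$. Then the nearest point projection maps the segment $\overline{pq}$ diffeomorphically onto an arc of $K$ from $p$ to $q$, and $u\cdot\gamma'\neq0$ on this closed arc.
\end{lemma}

\begin{proof}
The point $p+tu$, $0\leq t\leq\ell$, is within distance $1$ of $K$. So it has a unique nearest point $\gamma(\sigma(t))$, with $\sigma$ smooth. Differentiating $(p+tu-\gamma(\sigma))\cdot\gamma'(\sigma)=0$ gives
\[
\bigl(1-(p+tu-\gamma(\sigma))\cdot\gamma''(\sigma)\bigr)\,\sigma'=u\cdot\gamma'(\sigma).
\]
The first factor is positive, since $\kappa<1$. Thus $\sigma'=a(t)\,u\cdot\gamma'(\sigma)$ with $a>0$. If $u\cdot\gamma'(\sigma(t))$ vanished for one $t$, then $\sigma$ would be constant by uniqueness for this differential equation, contrary to $p\neq q$. Hence $\sigma'$ and $u\cdot\gamma'(\sigma)$ never vanish. In particular $u\cdot\gamma(\sigma(t))$ is strictly increasing, so the arc is embedded.
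\end{proof}

\begin{proposition}\label{direction}
Let $K$ be smooth with $IR(K)>1$, and assume that its projection to the $(x,y)$-plane is a diagram $D$. Let $h=\frac\pi2z$ on $K$. Then,
\begin{align}
\alpha(K)&\leq\frac1\pi\int_K\max(|h'|,|\varphi'|)\,ds,\label{dir1}\\
\TB(K)&\geq w(D)-\frac1{2\pi}\int_K|h'+\varphi'|\,ds-\frac1\pi\int_K(\varphi'\sgn h')_+\,ds.\label{dir2}
\end{align}
\end{proposition}

\begin{proof}
Call a crossing short if its vertical chord has length at most $2$. Lemma \ref{chord} assigns to each short crossing an arc of $K$ on which $z'\neq0$. Choose a longest such arc, discard all the arcs having an endpoint in it, and repeat. An arc which is not discarded cannot contain the chosen arc, so it is disjoint from it. We obtain disjoint arcs $A_1,\dots,A_m$ such that every short crossing has at least one of its two points in $\bigcup A_j$.

The integrands in the statement do not depend on the direction of the parameter. For the following computations, traverse each $A_j$ upward, and write
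\[
\int_{A_j}h'=d_j>0,\qquad\int_{A_j}\varphi'=\theta_j+2\pi k_j,\qquad0<|\theta_j|<\pi,\quad k_j\in\mathbf{Z}.
\]
This is possible since the crossing is transverse.

\textbf{Step 1. Removing the short crossings.} By Lemma \ref{chord}, the vertical chord of $A_j$ is a section of the embedded normal disc bundle over $A_j$, and it vanishes at the ends. Multiplying these sections by $\lambda\in[0,1]$ is an isotopy which replaces all the $A_j$ by their chords. Throughout the isotopy, $z$ has positive derivative on each moving arc.

The new projection is $D$ with the loops $\beta(A_j)$ erased. In place of the $j$th loop it has a corner with turning angle $\theta_j$, and no other branch passes through this corner. Round the corner by a small circular arc tangent to both branches. On this arc, let $h$ be the affine function of $\varphi$ with the given end values. The link type does not change, since the part of the link over a small disc about the corner is a single ascending arc, before and after rounding.

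We obtain a diagram $D_1$ of $K$. Its crossings are crossings of $D$ which are not short, so $h$ is a height function for $D_1$. As the circular arcs shrink, the contributions of the $j$th one to $\int\max(|h'|,|\varphi'|)$ and $\int|h'+\varphi'|$ tend to $\max(d_j,|\theta_j|)$ and $|d_j+\theta_j|$.

\textbf{Step 2. Proof of (\ref{dir1}).} Since $|\theta_j|\leq|\theta_j+2\pi k_j|$,
\[
\max(d_j,|\theta_j|)\leq\int_{A_j}\max(|h'|,|\varphi'|).
\]
Apply Corollary \ref{cor}(i) to $D_1$ and pass to the limit.

\textbf{Step 3. Proof of (\ref{dir2}).} A nonzero horizontal vector is transverse to every ascending arc. So the blackboard framing of $D$ can be carried through Step 1 as a horizontal vector field. Along the $j$th arc it turns counterclockwise by $2\pi k_j$ more than the blackboard framing of $D_1$. These are $k_j$ right-handed full twists, and hence
\[
w(D)=w(D_1)+\sum k_j.
\]
Let $e_j=d_j+\theta_j>-\pi$. If $k_j\leq0$, the triangle inequality gives
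\[
2\pi k_j+|e_j|\leq|e_j+2\pi k_j|\leq\int_{A_j}|h'+\varphi'|.
\]
If $k_j\geq1$, then $\int_{A_j}\varphi'>\pi$ and $|e_j|<e_j+2\pi$, so
\[
2\pi k_j+|e_j|<(e_j+2\pi k_j)+2\pi\leq\int_{A_j}|h'+\varphi'|+2\int_{A_j}(\varphi'\sgn h')_+.
\]
Proposition \ref{lift} for $D_1$ gives, in the limit,
\[
\TB(K)\geq w(D)-\frac1{2\pi}\sum_j(2\pi k_j+|e_j|)-\frac1{2\pi}\int_{K-\bigcup A_j}|h'+\varphi'|.
\]
Inserting the two preceding estimates proves (\ref{dir2}).
\end{proof}

We now average over the vertical direction $n\in S^2$, in the manner of I. F\'ary [Fa]. The average is denoted by $\langle\,\cdot\,\rangle$.

\begin{lemma}\label{average}
At a point of $K$ with curvature $\kappa\leq1$,

i. $\langle|h'|\rangle=\frac\pi4$, $\langle|\varphi'|\rangle=\kappa$, and $\langle(\varphi'\sgn h')_+\rangle=\frac\kappa2$.

ii. $\langle|h'+\varphi'|\rangle=\langle\max(|h'|,|\varphi'|)\rangle<1.163$.
\end{lemma}

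\begin{proof}
Take a positive orthonormal frame $T,N,B$ with $\gamma'=T$ and $\gamma''=\kappa N$, and write $n=tT+\sqrt{1-t^2}\,(\cos\psi\,N+\sin\psi\,B)$. Then $t$ and $\psi$ are independent and uniformly distributed in $[-1,1]$ and $[0,2\pi]$, and
\[
h'=\frac\pi2t,\qquad\varphi'=\frac{n\cdot(\gamma'\times\gamma'')}{1-t^2}=\frac{\kappa\sin\psi}{\sqrt{1-t^2}}.
\]
The first two averages in (i) follow by integration. The symmetry $\psi\mapsto-\psi$ fixes $h'$ and changes the sign of $\varphi'$. This gives the third average and the equality in (ii).

For the inequality we may take $\kappa=1$. Substitute $t=\sin\eta$, and put $m=\frac\pi4\sin2\eta$. Then
\[
\langle\max(|h'|,|\varphi'|)\rangle=\frac2\pi\int_0^{\pi/2}\!\!\int_0^{\pi/2}\max(m,\sin\psi)\,d\psi\,d\eta=\frac2\pi\int_0^{\pi/2}H(m)\,d\eta,
\]
where $H(m)=m\arcsin m+\sqrt{1-m^2}$. Since $H'=\arcsin$, the Taylor series $H=1+\frac12m^2+\frac1{24}m^4+\cdots$ has nonnegative coefficients. The remaining ones add up to $H(1)-\frac{37}{24}=\frac\pi2-\frac{37}{24}<0.03$. Hence
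\[
H(m)\leq1+\tfrac12m^2+\tfrac1{24}m^4+0.03\,m^6\qquad\text{on }[0,1].
\]
The means of $\sin^2$, $\sin^4$ and $\sin^6$ are $\frac12$, $\frac38$ and $\frac5{16}$. So the average is at most
\[
1+\frac14\Bigl(\frac\pi4\Bigr)^2+\frac1{64}\Bigl(\frac\pi4\Bigr)^4+\frac{0.15}{16}\Bigl(\frac\pi4\Bigr)^6<1+0.1543+0.0060+0.0023<1.163.\qedhere
\]
\end{proof}

\begin{proposition}\label{uniform}
Let $K$ be a $C^{1,1}$ link of length $L$ with $IR(K)=1$. Then,
\[
\alpha(K)\leq\frac{1.163}\pi L,\qquad\alpha(K)\leq\frac L4+\frac1\pi\int_K\kappa\,ds,\qquad\TB(K)\geq\Wr(K)-\frac{2.163}{2\pi}L.
\]
\end{proposition}

\begin{proof}
By Lemma \ref{smooth}, it suffices to prove these inequalities for smooth links with $IR>1$. Then $\kappa<1$, and Proposition \ref{direction} holds for almost every direction. Average (\ref{dir1}) and (\ref{dir2}) by Lemma \ref{average}. For the second inequality, use $\max(|h'|,|\varphi'|)\leq|h'|+|\varphi'|$.
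\end{proof}

\section{Examples}

\begin{example}
A union of $m$ distant unit circles has ropelength $2\pi m$ and arc index $2m$. So the best constant in Theorem 1(i) lies between $2.7$ and $\pi$. A larger constant may hold for nontrivial nonsplit links. It cannot exceed $2\pi$, since the tight Hopf link has ropelength $8\pi$ and arc index $4$.
\end{example}

\begin{example}
The $(2,m)$ torus knots have braid index and bridge number $2$, so these invariants give no growing bound. By Theorem 2, their ropelength exceeds $2.7(m+2)$. For large $m$, this is within a factor of $3$ of the configurations cited in \emph{[Kl]}. For alternating knots in general, Theorem 2 improves on the bound $L(L-17.334)\geq16\pi\Cr$ of \emph{[Di1]} from $11$ crossings on. At $100$ crossings, the two bounds are about $275$ and $80$.
\end{example}

\begin{example}
Close up $m$ turns of the helix $(2\cos t,2\sin t,2t)$ by an arc running back outside it, parallel to its axis. This gives unknots whose ropelength is of order $m$ and whose writhe is $(1-1/\sqrt2)m+o(m)$, see \emph{[Fu]}. So the error term in Theorem 3 has the correct order.
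\end{example}

\begin{example}
Theorem 1 has no linear converse. The $(m,m+1)$ torus knot has arc index $2m+1$ and crossing number $m^2-1$. By \emph{[BS]}, its ropelength is at least of order $m^{3/2}$.
\end{example}

\section{Nonuniform Thickness}

The height function of Section 4 must increase at a rate set by the thinnest part of the rope, so it cannot give a bound independent of $\mu$. Instead, we cut space into cubes adapted to $\mu$, and we lay their contents side by side to obtain a diagram to which Corollary \ref{cor}(ii) applies.

Multiplying $\mu$ by a constant does not change $\Rop(K,\mu)$. So we assume that $AIR(K,\mu)=2$. For $q=\gamma(s)$, a unit normal vector $v$ at $q$, and $0<r\leq1$, the weighted exponential map of [Du] is
\[
\exp^\mu(q,rv)=q-r^2\mu\mu'\gamma'+r\mu\sqrt{1-(r\mu')^2}\,v.
\]
This point is at distance $r\mu(q)$ from $q$. We need only two facts, which are Proposition 7(i) and Proposition 6 (with Corollary 1) of [Du]. First, $|\mu'|<1$. Second, $q$ is a closest point to $\exp^\mu(q,rv)$ in the weighted distance:
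\begin{equation}\label{closest}
\Vert\exp^\mu(q,rv)-x\Vert\geq r\mu(x)\qquad\text{for all }x\in K.
\end{equation}

\begin{lemma}\label{local}
i. $|\mu(x)-\mu(q)|\leq\Vert x-q\Vert$ for all $x,q\in K$.

ii. Let $q\in K$, let $T$ be the unit tangent at $q$, and let $\rho=10^{-4}\mu(q)$. Then $K\cap B(q,\rho/2)$ is contained in an arc $J_q$ of $K$ on which $T\cdot\gamma'\geq\frac12$.
\end{lemma}

\begin{proof}
i. Use (\ref{closest}) with $r=1$ and the triangle inequality, and then exchange $x$ and $q$.

ii. Write $\mu=\mu(q)$ and $y=x-q$, and take $v$ in the direction of the normal component $y^N$. By (i), $\mu(x)^2\geq\mu^2-2\mu\Vert y\Vert$. Squaring (\ref{closest}) and using $|\mu'|<1$, we obtain
\[
2r\mu\sqrt{1-r^2}\,\Vert y^N\Vert\leq\Vert y\Vert^2+4r^2\mu\Vert y\Vert.
\]
Take $r=10^{-2}$. If $\Vert y\Vert\leq4r^2\mu$, then $\Vert y^N\Vert\leq0.041\Vert y\Vert$. Thus every chord from $q$ of length at most $4\cdot10^{-4}\mu(q)$ makes an angle less than $\frac1{20}$ with the tangent line at $q$.

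By (i), this applies at both ends of every chord of $K\cap\bar B(q,\rho)$. Compare a chord $\overline{xx'}$ with the tangent line at $x$, then with $\overline{qx}$, and then with $T$. It follows that all chords and tangent lines of $K\cap\bar B(q,\rho)$ make angles less than $\frac3{20}$ with the line of $T$. In particular, $f(x)=T\cdot(x-q)$ is injective on this set, so the set contains no whole component of $K$. Follow $K$ from $q$ in both directions until it first meets $\partial B(q,\rho)$, and call this arc $J_q$. Then $T\cdot\gamma'\geq\frac12$ on $J_q$, and $f(J_q)\supset[-\rho/2,\rho/2]$. The injectivity of $f$ gives $K\cap B(q,\rho/2)\subset J_q$.
\end{proof}

\begin{definition}
A polygonal link is graded if, for each edge $e$, at most $160$ edges come within distance $|e|$ of $e$, where $|e|$ is the length of $e$.
\end{definition}

\begin{proposition}\label{polygon}
$K$ is isotopic to a graded polygonal link with at most $2\cdot10^6\int_Kds/\mu$ edges.
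\end{proposition}

\begin{proof}
Let $\delta=10^{-6}$, and call $\int ds/\mu$ the weighted length. By Lemma \ref{local}, each component has weighted length more than $\delta$. Divide $K$ into arcs of weighted length between $\delta/2$ and $\delta$, and let $P$ be the inscribed polygon. If one of these arcs has length $\ell$ and contains $x$, then $\ell/(\mu(x)+\ell)\leq\delta$, so $\ell\leq2\delta\mu(x)$.

Parametrize each edge of $P$ affinely by the parameter of its arc, and let $\gamma_\lambda=(1-\lambda)\gamma+\lambda P$. Suppose that $\gamma_\lambda(s)=\gamma_\lambda(s')$ with $\mu(s')\leq\mu(s)$, and put $q=\gamma(s)$. Then $\Vert\gamma(s')-q\Vert\leq4\delta\mu(q)$. So the arcs of the subdivision containing $s$ and $s'$ lie in $J_q$. The function $T\cdot\gamma_\lambda$ has derivative at least $\frac12$ on these arcs and between them, and therefore $s=s'$. The same estimate excludes cusps. Hence $\gamma_\lambda$ is a piecewise smooth isotopy from $K$ to $P$.

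Let an edge $e'$ come within $|e|$ of $e$, and let $q',q$ be endpoints of $e',e$. Then $\Vert q-q'\Vert\leq4\delta\mu(q)+2\delta\mu(q')$, and Lemma \ref{local}(i) gives $\Vert q-q'\Vert\leq7\delta\mu(q)$. So the arc of $e'$ lies in $B(q,10\delta\mu(q))$. The part of $K$ in this ball lies in $J_q$. Its length is at most $40\delta\mu(q)$, and its weighted length is at most $80\delta$. Hence there are at most $160$ such edges $e'$.
\end{proof}

From now on, all cubes have edges parallel to the axes. For a cube $Q$, let $Q^+$ be the solid cross formed by $Q$ and the six translates of $Q$ which share a face with it. The six outermost squares of $Q^+$ are its \emph{ends}. A tangle $T\subset Q$ with endpoints in the open faces extends to a tangle $T^+\subset Q^+$ by segments perpendicular to the faces.

Let $E=[0,1]^3$. In the interior of one vertical face of $E$, fix six squares, called \emph{ports}, with horizontal and vertical sides and with disjoint projections to the $(x,y)$-plane. For one cube $Q$, fix an orientation preserving PL homeomorphism $g_Q:Q^+\to E$ which maps the ends onto the ports by similarities. Define $g_Q$ for all other cubes by translation and dilation.

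\begin{definition}
A polygonal link $P$ is generic for $Q$ if it meets $\partial Q$ transversally, away from the vertices of $P$ and the edges of $Q$, and any two points of $P$ on the same face differ in both coordinates of that face. In this case, let
\[
n(Q)=\#(P\cap\partial Q),\qquad c(Q)=\inf\Vert D\Vert.
\]
The infimum is over the diagrams $D$, perpendicular to the boundary at their endpoints, of the tangles isotopic to $g_Q((P\cap Q)^+)$ relative to $\partial E$.
\end{definition}

\begin{lemma}\label{glue}
There is a universal constant $C_1$ with the following property. If $Q$ is divided into eight equal cubes $Q_1,\dots,Q_8$, and $P$ is generic for all nine cubes, then
\[
c(Q)\leq\sum_jc(Q_j)+C_1\sum_jn(Q_j).
\]
\end{lemma}

\begin{proof}
A \emph{cable} is an embedding of $S\times[0,1]$, where $S$ is a square. Its \emph{strands} are the images of the segments $\{p\}\times[0,1]$, and its core is the central strand. We construct a system of cables which does not depend on $P$, and then we estimate the cost of each strand.

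\textbf{Step 1. Separating the cubes.} Shrink $Q_j$ about its center by the factor $\frac15$ to a cube $G_j$. Then $G_j^+$ lies in the interior of $Q_j$. There are $36$ squares $S$ which are faces of the $Q_j$. To each we assign a cable in $Q^+$. Its core lies on the line perpendicular to $S$ through the center of $S$, and its cross sections are translated and dilated copies of $S$. If $S$ is a common face of $Q_i$ and $Q_j$, the cable is the prism joining the facing ends of $G_i^+$ and $G_j^+$. If $S\subset\partial Q\cap Q_j$, the cable runs as a prism from an end of $G_j^+$ to $S$, and then widens linearly to a quarter of an end of $Q^+$. The cables are disjoint except along the edges of these quarters.

Shrink each tangle $P\cap Q_j$ radially into $G_j$, leaving radial segments behind. Then rescale the cross sections parallel to each $S$, so as to move these segments and their extensions into the arms of $G_j^+$ and the cable of $S$. This is an isotopy of $(P\cap Q)^+$ relative to $\partial Q^+$. The result consists of the copies of $(P\cap Q_j)^+$ in $G_j^+$, together with the strands $\{p\}\times[0,1]$, $p\in P\cap S$. There are at most $\sum n(Q_j)$ strands.

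\textbf{Step 2. Placing the pieces side by side.} Apply $g_Q$. The eight maps $g_Q\circ g_{G_j}^{-1}$ are disjoint orientation preserving PL embeddings of $E$ into its interior. By the disc theorem [RS], an isotopy of $E$ fixed on $\partial E$ takes them to maps $x\mapsto\varepsilon x+a_j$ whose images $E_j$ have disjoint projections. The tangle in $E_j$ is now a dilated copy of $g_{Q_j}((P\cap Q_j)^+)$. The cables are carried along. Each end of a cable is a similarity onto a port of some $E_j$ or onto a quarter of a port of $E$.

\textbf{Step 3. Flattening the cables.} Up to isotopy fixing their ends, the cables are determined by their framed cores. Move the cores so that they leave the ports perpendicularly, and so that their projections otherwise avoid those of the $E_j$. Arrange that the projections have only transverse double points, except near the ports of $E$, where two of the four cables arrive above the other two. Taper each cable near its ends, and make it thin elsewhere.

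Call a stretch of a cable \emph{flat} if its cross sections are perpendicular to the projection of the core and have two horizontal sides. Both ends of each cable are flat. So the cable can be made flat except for a whole number of quarter turns. Full turns are absorbed by adding kinks to the core. For the remaining quarter turns, we use the model cable whose strand through $(a,b)\in[0,1]^2$ is the polygon
\begin{equation}\label{model}
(a,-1,2+b)\to(a,b,2+b)\to(a,b,a)\to(2,b,a).
\end{equation}
It is flat at both ends. The $a$-direction is horizontal at the entrance, and the $b$-direction is horizontal at the exit. So it accounts for an odd number of quarter turns, and at most three small copies of it are needed in each cable. We place them away from the crossings of the cores. All these choices are made once, independently of $P$ and $Q$.

\textbf{Step 4. The diagram.} The points of $P\cap S$ differ in both coordinates. Hence their strands have disjoint projections along each flat stretch, and the total curvature of each projected strand is bounded by a universal constant. Outside the $E_j$, crossings occur in three kinds of places.

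Where two cores cross, one overpass on each strand of the upper stretch suffices. The same holds for the upper cables near a port of $E$. In a copy of (\ref{model}), each strand projects to two perpendicular segments. Every crossing there has the first segment of one strand above the last segment of another, so again one overpass per strand suffices.

The number of these places is fixed. After rounding the corners, each strand therefore contributes at most a universal constant $C_1$ to $\Vert D\Vert$. In each $E_j$, insert a diagram which nearly realizes $c(Q_j)$. Since $\Vert D\Vert$ is invariant under dilation, the lemma follows.
\end{proof}

The next proof uses a randomly shifted dyadic grid, a device familiar from the work of S. Arora [Ar].

\begin{proposition}\label{graded}
There is a universal constant $C$ such that $\alpha(P)\leq CN$ for every graded polygonal link $P$ with $N$ edges.
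\end{proposition}

\begin{proof}
After a generic rotation, no edge is parallel to a coordinate plane, and edges on distinct lines project to distinct lines in each coordinate plane. Dilate and translate so that $P\subset(0,1)^3$. Choose $v$ uniformly in $[0,1]^3$, and let $Q_0=[0,2]^3-v$. Then $P$ lies in the interior of $Q_0$, and for almost every $v$ it is generic for all dyadic subcubes of $Q_0$.

Starting from $Q_0$, divide a cube into eight whenever it meets more than $160$ edges. Let $\mathcal{T}$ be the set of all cubes which occur. Since $P$ is graded, a divided cube which meets an edge $e$ has diameter more than $|e|$. So $\mathcal{T}$ is finite, and a cube of $\mathcal{T}$ with side $r\leq1$ can meet $e$ only if $r>|e|/(2\sqrt3)$.

For each $r=1,\frac12,\frac14,\dots$, the grid of side $r$ is uniformly distributed. So the expected number of points of $e$ on its planes is at most $\sqrt3|e|/r$. Each such point lies on two cubes of the grid. Summing the geometric series, the expected contribution of $e$ to $\sum_{Q\in\mathcal{T}}n(Q)$ is at most
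\[
\sum_{r>|e|/(2\sqrt3)}\frac{2\sqrt3\,|e|}{r}\leq24.
\]
Fix a generic $v$ for which $\sum_{Q\in\mathcal{T}}n(Q)\leq24N$.

An undivided cube $Q$ meets at most $160$ edges. Since $g_Q$ is a fixed PL map, the tangle $g_Q((P\cap Q)^+)$ has a bounded number of edges. So it has a diagram with a bounded number of crossings and bounded total curvature. Thus $c(Q)\leq C_2$ for a universal $C_2$, and $c(Q)=0$ if $Q$ misses $P$. An undivided cube which meets $P$ either has $n(Q)\geq1$ or contains a whole component. So there are at most $25N$ such cubes. Applying Lemma \ref{glue} to every divided cube gives
\[
c(Q_0)\leq25C_2N+24C_1N.
\]
The link $g_{Q_0}(P)$ is isotopic to $P$. Hence $\alpha(P)\leq2c(Q_0)$ by Corollary \ref{cor}(ii).
\end{proof}

\subsection{Proofs of the Theorems}

\textbf{Theorem 1} follows from Proposition \ref{uniform} after scaling to $IR(K)=1$, since $2.7\cdot1.163<\pi$. \textbf{Theorem 2} follows from Theorem 1 and (\ref{MB}).

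\begin{proof}
\textbf{Theorem 3}

Part (i) follows from Proposition \ref{uniform}, since $2.163/(2\pi)<0.35$. For (ii), apply (i) and (\ref{PS}) to $K$ and to $K^*$, which has writhe $-\Wr(K)$. This gives
\[
\pm\Wr(K)-0.35\Rop(K)\leq\pm\nu(K)-1.\qedhere
\]
\end{proof}

\begin{proof}
\textbf{Theorem 4}

With the normalization $AIR(K,\mu)=2$, one has $\int_Kds/\mu=2\Rop(K,\mu)$. Propositions \ref{polygon} and \ref{graded} give $\alpha(K)\leq4\cdot10^6\,C\Rop(K,\mu)$. The statement for alternating links follows from (\ref{MB}).
\end{proof}

\section{References}

[A]\qquad V. I. Arnold, \textit{Topological Invariants of Plane Curves and Caustics}, University Lecture Series 5, Amer. Math. Soc., 1994.

[Ar]\qquad S. Arora, \textit{Polynomial time approximation schemes for Euclidean traveling salesman and other geometric problems}, J. ACM \textbf{45} (1998) 753--782.

[BS]\qquad G. Buck and J. Simon, \textit{Thickness and crossing number of knots}, Topology Appl. \textbf{91} (1999) 245--257.

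[CDG]\qquad J. Cantarella, D. DeTurck and H. Gluck, \textit{Upper bounds for the writhing of knots and the helicity of vector fields}, in Knots, Braids, and Mapping Class Groups, AMS/IP Stud. Adv. Math. \textbf{24} (2001) 1--21.

[CFM]\qquad J. Cantarella, X. W. Faber and C. A. Mullikin, \textit{Upper bounds for ropelength as a function of crossing number}, arXiv:math/0210245.

[CKS]\qquad J. Cantarella, R. B. Kusner and J. M. Sullivan, \textit{On the minimum ropelength of knots and links}, Invent. Math. \textbf{150} (2002) 257--286.

[C]\qquad P. R. Cromwell, \textit{Embedding knots and links in an open book I: Basic properties}, Topology Appl. \textbf{64} (1995) 37--58.

[DDS]\qquad E. Denne, Y. Diao and J. M. Sullivan, \textit{Quadrisecants give new lower bounds for the ropelength of a knot}, Geom. Topol. \textbf{10} (2006) 1--26.

[Di1]\qquad Y. Diao, \textit{The lower bounds of the lengths of thick knots}, J. Knot Theory Ramifications \textbf{12} (2003) 1--16.

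[Di2]\qquad Y. Diao, \textit{Braid index bounds ropelength from below}, J. Knot Theory Ramifications \textbf{29} (2020) 2050019.

[Di3]\qquad Y. Diao, \textit{The ropelength conjecture of alternating knots}, Math. Proc. Cambridge Philos. Soc. \textbf{177} (2024) 367--369; arXiv:2208.00123.

[Du]\qquad O. C. Durumeric, \textit{Nonuniform thickness and weighted distance}, arXiv:0705.2407.

[DP]\qquad I. Dynnikov and M. Prasolov, \textit{Bypasses for rectangular diagrams. A proof of the Jones conjecture and related questions}, Trans. Moscow Math. Soc. (2013) 97--144; arXiv:1206.0898.

[Fa]\qquad I. F\'ary, \textit{Sur la courbure totale d'une courbe gauche faisant un n\oe ud}, Bull. Soc. Math. France \textbf{77} (1949) 128--138.

[Fu]\qquad F. B. Fuller, \textit{The writhing number of a space curve}, Proc. Nat. Acad. Sci. USA \textbf{68} (1971) 815--819.

[Kl]\qquad A. R. Klotz, \textit{LLM-assisted advances in the ropelength problem}, arXiv:2611.14234.

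[KA]\qquad A. R. Klotz and C. J. Anderson, \textit{Ropelength and writhe quantization of 12-crossing knots}, arXiv:2305.17204.

[LSDR]\qquad R. A. Litherland, J. Simon, O. Durumeric and E. Rawdon, \textit{Thickness of knots}, Topology Appl. \textbf{91} (1999) 233--244.

[MB]\qquad H. R. Morton and E. Beltrami, \textit{Arc index and the Kauffman polynomial}, Math. Proc. Cambridge Philos. Soc. \textbf{123} (1998) 41--48.

[P1]\qquad O. Plamenevskaya, \textit{Bounds for the Thurston--Bennequin number from Floer homology}, Algebr. Geom. Topol. \textbf{4} (2004) 399--406.

[P2]\qquad O. Plamenevskaya, \textit{Transverse knots and Khovanov homology}, Math. Res. Lett. \textbf{13} (2006) 571--586.

[RS]\qquad C. P. Rourke and B. J. Sanderson, \textit{Introduction to Piecewise-Linear Topology}, Springer, 1972.

[S]\qquad A. Shumakovitch, \textit{Rasmussen invariant, slice-Bennequin inequality, and sliceness of knots}, J. Knot Theory Ramifications \textbf{16} (2007) 1403--1412.

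[T]\qquad M. B. Thistlethwaite, \textit{Kauffman's polynomial and alternating links}, Topology \textbf{27} (1988) 311--318.

\end{document}
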